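\documentclass[10pt]{amsart}
\usepackage{amscd,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\PGSp}{\operatorname{PGSp}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\UU}{\operatorname{U}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\disc}{\mathrm{disc}}
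\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\W}{\mathcal W}

\title[Refined LLC for $\Spin(2n+1)$]{The refined local Langlands conjecture for $\Spin(2n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a non-archimedean local field of characteristic $0$. We prove all the endoscopic character identities for the split group $\Spin_{2n+1}(F)$, for every $n$ and every residue characteristic. They index the members of each $L$-packet canonically by the irreducible representations of the component group, which need not be abelian. The case $n=2$ is that of $\Sp_4(F)$.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $F$ be a finite extension of $\Q_p$ and put $WD_F=W_F\times\SL_2(\C)$. For a split group $G$, write $\Pi(G)$ for the set of irreducible smooth representations of $G(F)$ and $\Phi(G)$ for the set of $L$-parameters $WD_F\to\hat G$, both up to equivalence. The local Langlands conjecture asks for a finite-to-one surjection $\Pi(G)\to\Phi(G)$. Its refined form asks that the fiber over $\varphi$ be indexed by the irreducible representations of the component group $A_\varphi$, in such a way that the endoscopic character identities hold.

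Gan and Takeda \cite{GT} constructed the surjection for $\Sp_4$ by restriction from $\GSp_4$, following Gelbart and Knapp \cite{GK}, and showed that its fibers have the predicted size. They noted that a natural indexing should come from twisted character relations, and that their argument extends to other pairs of groups only if restriction is multiplicity free. The character identities for $\GSp_4$ were later proved by Chan and Gan \cite{CG}. For the series $\Sp_{2n}$, the refined conjecture is a theorem of Arthur \cite{A2,AGIKMS}, and Xu \cite{X2} has lifted the packets to $\GSp_{2n}$.

The group $\Sp_4=\Spin_5$ also belongs to the series $\Spin_{2n+1}$, which Arthur's theorem does not cover. M\oe glin \cite{M} has constructed the stable packets of $\GSpin_{2n+1}$, without computing the coefficients in the transfer formulas. Already for $n=3$, however, restriction to $\Spin_{2n+1}$ has multiplicities and $A_\varphi$ can be non-abelian. The closest earlier work in such a situation is that of Hiraga and Saito \cite{HS} on inner forms of $\SL_n$; see also \cite{AsC} for small even spin groups. We prove the following.
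\vskip 10pt

\noindent{\bf \underline{Main Theorem}}\\
\noindent Let $n\geq1$ and fix a Whittaker datum $\mathfrak w$ of $\Spin_{2n+1}$. There is a surjection
\[ \LL:\Pi(\Spin_{2n+1})\longrightarrow\Phi(\Spin_{2n+1}) \]
and, for each $\varphi$, a bijection $\rho\mapsto\varpi_\rho$ from the set of irreducible representations of
\[ A_\varphi=\pi_0\big(Z_{\PGSp_{2n}(\C)}(\varphi)\big) \]
onto the fiber $\LL_\varphi$, with the following properties.
\vskip 5pt

\noindent (i) Let $\varphi$ be tempered and let $s$ be a semisimple element of its centralizer. Let $H^1$ be the endoscopic group attached to $(\varphi,s)$, and $\Theta^{H^1}_\varphi$ the stable character of $H^1$ attached to $\varphi$ in \S\ref{S:descent}. Then, for transfer normalized by $\mathfrak w$,
\[ \Theta^{H^1}_\varphi(f^{H^1})=\sum_\rho\tr\rho(s)\cdot\tr\varpi_\rho(f),\qquad f\in C_c^\infty(\Spin_{2n+1}(F)). \]
For arbitrary $\varphi$, the same holds with $\varpi_\rho$ replaced by its standard module.
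\vskip 5pt

\noindent (ii) If $\varphi$ is tempered, then $\varpi_\rho$ is $\mathfrak w$-generic exactly when $\rho$ is trivial.
\vskip 5pt

\noindent (iii) The representation $\varpi_\rho$ is tempered exactly when $\varphi$ is, and is square-integrable exactly when the image of $\varphi$ lies in no proper parabolic subgroup.
\vskip 5pt

\noindent (iv) Let $\phi:WD_F\to\GSp_{2n}(\C)$ lift $\varphi$. Let $\pi_\eta$ be the representation of $\GSpin_{2n+1}(F)$ attached to $\phi$ and a character $\eta$ of its component group $A_\phi\subset A_\varphi$. Then
\[ \pi_\eta|_{\Spin_{2n+1}(F)}=\bigoplus_\rho\dim\Hom_{A_\phi}(\eta,\rho)\cdot\varpi_\rho. \]

\noindent (v) The map $\LL$ and the bijections $\rho\mapsto\varpi_\rho$ are uniquely determined by (i).
\vskip 10pt

The main assertion is (i), which makes the parametrization canonical. Property (iv), predicted by Adler and Prasad \cite{AP}, is a by-product. When $n=2$, the map $\LL$ is that of \cite{GT}, by \cite{CG}.

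Twisted endoscopy for $\GSpin_{2n+1}$ attaches to $s\in A_\varphi$ an operator $J(s,\pi)$ which intertwines $\pi$ with a quadratic twist of itself. The multiplicities in (iv) depend only on the commutators of these operators. For (i), one needs their exact multiplication law, including all signs. We use the trace formula to compare several local parameters, over unrelated fields, which carry an action of the same finite group. This shows that the multiplication law depends only on a few universal signs. The cocycle identity settles the matter when $n$ is even, and leaves one sign when $n$ is odd. We compute that sign in a single packet of $\SO_7(\Q_p(\sqrt p))$, using the automorphism $\sqrt p\mapsto-\sqrt p$.

The study of restriction through such operators, and their normalization by twisted transfer, are due to Hiraga and Saito \cite{HS}. The trace formula twisted by a character is used for similar purposes there and in \cite{X2}, and the comparison with $\GL_{2n}\times\GL_1$ follows \cite{A2,GeT}. Like \cite{A2}, we rely on the stabilization of the twisted trace formula \cite{MW}. The weighted fundamental lemma which it requires is proved in the preprint \cite{HD}. We do not treat the non-split inner form of $\Spin_{2n+1}$, or the even spin groups.

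\section{\bf From $\GSpin_{2n+1}$ to $\Spin_{2n+1}$}\label{S:descent}

Let $G_n$ be the split group $\GSpin_{2n+1}$, with $G_0=\GL_1$. The spinor norm $\nu:G_n\to\GL_1$ has kernel $\Spin_{2n+1}$ and is $z\mapsto z^2$ on the center. Through $\nu$, characters of $F^\times$ are characters of $G_n(F)$. We write $i=\sqrt{-1}$.

A parameter of $G_n$ is a map $\phi:WD_F\to\GSp(V)$, with $V$ symplectic of dimension $2n$. Denote its similitude character by $\mu$, and put $\alpha^*=\alpha^\vee\otimes\mu$. A constituent of $\phi$ is {\bf symplectic} if it has a nondegenerate alternating form with similitude $\mu$. We call $\phi$ {\bf discrete} if its irreducible constituents are symplectic and distinct. Every $\phi$ has the form $\alpha\oplus\phi_0\oplus\alpha^*$ with $\phi_0$ discrete.

Let $S_\phi$ be the group of pairs $(s,\omega)$ with $s\in\Sp(V)$, $\omega$ a character such that $\omega^2=1$, and
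\[ s\,\phi(w)\,s^{-1}=\omega(w)\phi(w)\qquad(w\in WD_F). \]
We write $s$ for the pair and $\omega_s$ for $\omega$. If $\varphi$ is the projectivization of $\phi$, then $A_\varphi=\pi_0(S_\phi/\pm1)$; we take this as the definition when $V=0$. As in \cite{GT}, the map $s\mapsto\omega_s$ gives an exact sequence
\[ 1\longrightarrow A_\phi\longrightarrow A_\varphi\longrightarrow I(\phi)\longrightarrow1. \]
Here $I(\phi)$ is the group of characters of order at most $2$ which fix $\phi$ under twisting, and we define $I(\pi)$ likewise. The group $A_\phi$ is an elementary abelian $2$-group.
\vskip 10pt

\noindent\underline{\textbf{M\oe glin's packets}}
\vskip 5pt

Consider $\GL_d\times\GL_1$ for $d$ even, $\GL_d$ for $d$ odd, and $\Res_{E/F}\GL_d$ for $E/F$ quadratic, each twisted by its usual outer involution $\theta$. By a {\bf simple datum} we mean one of the twisted endoscopic data with group, respectively, $\GSpin_{d+1}$ or a quasi-split $\GSpin_d$; $\Sp_{d-1}$; and the quasi-split $\UU_d$. All twisted characters and transfer factors are Whittaker normalized, with the conventions of \cite{KS,AGIKMS}. The first two facts below are from \cite{M}; the extension of character identities which is admitted there is proved in \cite[XI]{MW}.

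\begin{enumerate}[(M1)]
\item If the parameter of a $\theta$-elliptic representation factors through a simple datum, then its twisted character is the transfer of a stable combination of discrete series of that datum. Its pseudo-coefficients transfer to zero for all other data.

\item For a discrete tempered parameter $\phi$ of $G_n$, let $\Theta_\phi$ be the stable combination thus attached to $(\phi,\mu)$, and $\Pi_\phi$ its support. The sets $\Pi_\phi$ partition the discrete series, and the $\Theta_\phi$ span the stable elliptic virtual characters. If $\phi$ is trivial on $\SL_2(\C)$, the members of $\Pi_\phi$ are supercuspidal.
\end{enumerate}

For $\phi=\alpha\oplus\phi_0\oplus\alpha^*$, define $\Theta_\phi=\alpha\rtimes\Theta_{\phi_0}$ by parabolic induction, where $\alpha$ also denotes the standard module with that parameter. It transfers to the twisted character of the standard module of $(\phi,\mu)$. For tempered $\phi$, the supports $\Pi_\phi$ of the $\Theta_\phi$ partition the tempered dual. By \cite{BG} and the description of Jordan blocks in \cite{M}:

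\begin{enumerate}
\item[(M3)] If $\phi$ is tempered and $\pi_0\in\Pi_{\phi_0}$, then $\alpha\rtimes\pi_0$ is multiplicity free of length $\#A_\phi/\#A_{\phi_0}$.
\end{enumerate}
\vskip 5pt

\noindent\underline{\textbf{Twisted transfer}}
\vskip 5pt

A semisimple $s\in S_\phi$, with $\omega=\omega_s$, defines an endoscopic datum $H$ for $(G_n,\omega)$. Its dual group is the centralizer of $s$, and $\phi$ factors through
\[ \mathcal H=\{(g,w)\in\GSp(V)\times W_F: sgs^{-1}=\omega(w)g\}. \]
The elliptic data are of two kinds.

\begin{enumerate}[$\bullet$]
\item $\omega=1$ and $s^2=1$. Then $H$ is the quotient of $G_a\times G_b$ by a central $\GL_1$, with $a+b=n$. The eigenspaces of $s$ for $1$ and $-1$ are parameters of the two factors.

\item $\omega=\omega_{E/F}\neq1$ and $s^4=1$. Then $H$ is the quotient of $\Res_{E/F}G_a\times\UU_b^\sharp$ by a central induced torus, where $2a+b=n$ and
\[ \UU_b^\sharp=\{(g,z)\in\UU_b\times E^\times:\det g=z/\bar z\}. \]
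The eigenspaces of $s$ for $1$ and $i$, which are representations of $WD_E$, give parameters of the two factors. Twisting by a character of $z$ reduces the theory of $\UU^\sharp_b$, with a fixed character of the central $\GL_1$, to that of $\UU_b$, which is in \cite{Mok}.
\end{enumerate}

The other data have general linear factors as well. In every case, the product of the stable characters of the factors is a stable character $\Theta^H_\phi$. Let $T(\phi,s)$ be its transfer to $G_n(F)$, so that $T(\phi,1)=\Theta_\phi$. We need the following properties.

\begin{enumerate}[(T1)]
\item There is a unique finite expansion
\[ T(\phi,s)(f)=\sum_\pi\tr\big(\pi(f)J(s,\pi)\big), \]
in which $\pi$ is irreducible and $J(s,\pi)\pi(g)=\omega_s(g)\pi(g)J(s,\pi)$.

\item $T(\phi,s)$ depends only on the conjugacy class of $(\phi,\pm s)$, and $T(\phi\otimes\chi,s)(f)=T(\phi,s)(\chi f)$. A change of Whittaker datum multiplies it by $\omega_s(c)$, for some $c\in F^\times$ independent of $s$.

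\item Suppose that $\phi=\alpha\oplus\phi_0\oplus\alpha^*$, where $\alpha$ and $\alpha^*$ are isotropic and orthogonal to $\phi_0$, and $s$ preserves the three summands. Then $T(\phi,s)$ is induced from $T(\phi_0,s)$ and the standard module $\alpha$. The latter is equipped with the $\omega_s$-intertwining operator which fixes its Whittaker functional.

\item If $\Wh(\pi)$ denotes the space of Whittaker coinvariants, then
\[ \sum_\pi\tr\big(J(s,\pi)\mid\Wh(\pi)\big)=1. \]

\item Let $H^1\subset H$ be the kernel of the character dual to the inclusion of the scalars in $\hat H$. It is the endoscopic group of $\Spin_{2n+1}$ attached to $(\varphi,s)$. Define $\Theta^{H^1}_\varphi$ to be the restriction of $\Theta^H_\phi$. Its transfer is the restriction of $T(\phi,s)$ to $\Spin_{2n+1}(F)$.
\end{enumerate}

Here (T1) is spectral transfer \cite{A1}, \cite[XI]{MW}. Properties (T2) and (T5) are formal properties of transfer factors; see \cite{KS,X1}. Property (T3) is parabolic descent, combined with automorphic induction for $\GL_d$ \cite{He,HI}.

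For (T4), one compares the regular terms of local character expansions; see \cite[\S9]{Sh}, \cite{Ko,V} and \cite[Appendix D]{AGIKMS}. This shows that the Whittaker traces of a stable virtual character and of its ordinary or $\theta$-twisted transfer agree up to a constant depending only on the endoscopic datum. Testing on a principal series shows that the constants needed here are $1$; for $\omega\neq1$, this reduces by (T3) to $\GL_2$ and \cite{HI}. Thus $\Theta^H_\phi$ has Whittaker trace $1$, and by (T5) so does $T(\phi,s)$.

We note two consequences. First, $T(\phi,s)$ depends only on the image of $s$ in $A_\varphi$. Indeed, let $T_s$ be a maximal torus in the centralizer of $s$ in $S_\phi^0$. Applying (T3) with $\phi_0=V^{T_s}$ shows that $T(\phi,\cdot)$ is constant on $sT_s$, and every semisimple element of $sS_\phi^0$ is conjugate into $sT_s$. Second, since $t\phi t^{-1}=\phi\otimes\omega_t$, property (T2) gives the equality of operators
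\begin{equation}\label{E:equiv}
J(t^{-1}st,\pi\otimes\omega_t)=J(s,\pi)\qquad(s,t\in A_\varphi).
\end{equation}

The remaining sections prove the following theorem.

\begin{Thm}\label{T:GSpin}
Let $\phi$ be a tempered parameter of $G_n$.
\begin{enumerate}[\upshape (a)]
\item $J(s,\pi)=0$ unless $\pi\in\Pi_\phi$.
\item For $\pi\in\Pi_\phi$, the scalars $\eta_\pi(a)=J(a,\pi)$ define a character of $A_\phi$, and $\pi\mapsto\eta_\pi$ is a bijection $\Pi_\phi\to\widehat{A_\phi}$.
\item Let $\pi\in\Pi_\phi$ and let $A_\pi\subset A_\varphi$ be the preimage of $I(\pi)$. Then $s\mapsto J(s,\pi)$ is a homomorphism or an anti-homomorphism on $A_\pi$.
\end{enumerate}
\end{Thm}

The two alternatives in (c) are exchanged by $s\mapsto s^{-1}$, and we shall not need to distinguish them.
\vskip 10pt

\noindent\underline{\textbf{Proof of the Main Theorem}}
\vskip 5pt

Every $\varphi$ has a lift $\phi$ with $\mu$ unitary, and two lifts differ by a twist. Every irreducible representation $\varpi$ of $\Spin_{2n+1}(F)$ occurs in the restriction of some $\pi\in\Pi(G_n)$, again unique up to twist; see \cite{X1}. We let $\LL(\varpi)$ be the projectivization of the parameter of $\pi$, which is defined by the Langlands classification if $\pi$ is not tempered. Property (iii) follows from (M2).

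Suppose that $\phi$ is tempered. Take $\pi\in\Pi_\phi$ and put $\eta=\eta_\pi$. By (\ref{E:equiv}) and (b), $A_\pi$ is the stabilizer of $\eta$. Decomposing $\End_{\Spin_{2n+1}(F)}(\pi)$ under conjugation by $G_n(F)$ shows that it is a sum of lines, one for each element of $I(\pi)$. Hence, by (c), $J(\cdot,\pi)$ induces an isomorphism or an anti-isomorphism
\[ \C[A_\pi]/\big(a-\eta(a):a\in A_\phi\big)\longrightarrow\End_{\Spin_{2n+1}(F)}(\pi). \]
Passing to transposes in the second case, we obtain
\[ \pi|_{\Spin_{2n+1}(F)}=\bigoplus_\xi M_\xi\otimes\varpi_{\eta,\xi},\qquad\tr\big(J(s,\pi)\mid M_\xi\big)=\tr\xi(s). \]
Here $\xi$ runs over the irreducible representations of $A_\pi$ above $\eta$, and the $\varpi_{\eta,\xi}$ are irreducible and distinct.

By Clifford theory, $(\eta,\xi)\mapsto\rho=\Ind_{A_\pi}^{A_\varphi}\xi$ is a bijection from conjugacy classes of such pairs onto the irreducible representations of $A_\varphi$. Put $\varpi_\rho=\varpi_{\eta,\xi}$, which is well defined by (\ref{E:equiv}). Members of $\Pi_\phi$ in different $I(\phi)$-orbits have disjoint restrictions. So $\rho\mapsto\varpi_\rho$ is a bijection onto $\LL_\varphi$, and (iv) holds.

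The coefficient of $\varpi_\rho$ in the restriction of $T(\phi,s)$ is a sum over the orbit of $\pi$. By (\ref{E:equiv}) it equals
\[ \sum_{t\in A_\varphi/A_\pi,\ t^{-1}st\in A_\pi}\tr\xi(t^{-1}st)=\tr\rho(s). \]
With (a) and (T5), this proves (i). Now (T4) reads $\sum_\rho\dim\Wh(\varpi_\rho)\tr\rho(s)=1$ for all $s$, which gives (ii).

In general, write $\phi=\alpha\oplus\phi_0\oplus\alpha^*$ with $\phi_0$ tempered and $\alpha$ having positive exponents. Then $A_\varphi$ is the preimage in $A_{\varphi_0}$ of the characters which fix $\alpha$. The argument above applies to the representations $\alpha\boxtimes\pi_0$ of the Levi subgroup, with the operators of (T3). Induction gives (i) for standard modules, and passage to Langlands quotients gives the bijection and (iv). Finally, (v) follows from the linear independence of the functions $\tr\rho$. \qed

\section{\bf Parameters with Symmetry}\label{S:frames}

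A {\bf frame} is a finite group $\Gamma$ with an exact sequence
\[ 1\longrightarrow C=\{\pm1\}^\Lambda\longrightarrow\Gamma\longrightarrow X\longrightarrow0, \]
where $X$ is an elementary abelian $2$-group which acts on $C$ by permuting the finite set $\Lambda$. Write $\Gamma(x)$ for the fiber over $x$. A {\bf $\Gamma$-space} is a symplectic representation $V=\bigoplus_{j\in\Lambda}V_j$ of $\Gamma$ in which $c\in C$ acts on $V_j$ by $c_j$. We allow $V_j=0$.

A {\bf realization} of $\Gamma$ over $F$ consists of a $\Gamma$-space $V$, a homomorphism $x\mapsto\omega_x$ from $X$ to the characters of $F^\times$, and a tempered $\phi:WD_F\to\GSp(V)$ such that
\[ s\,\phi(w)\,s^{-1}=\omega_x(w)\phi(w)\qquad(s\in\Gamma(x)). \]
Thus $\Gamma$ maps to $S_\phi$. Realizations with the same $\omega_x$ and $\mu$ can be added. A realization is {\bf hyperbolic} if it has a Lagrangian subspace stable under $\Gamma$ and $\phi$, and {\bf anisotropic} if it has no nonzero stable isotropic subspace. Every realization is the sum of a hyperbolic one and an anisotropic one.

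For $j\in\Lambda$, let $\Gamma_j$ be the stabilizer of $j$ in $\Gamma$, modulo $\{c:c_j=1\}$. It is an extension by $\{\pm1\}$ of the stabilizer $X_j\subset X$. Its irreducible representations $\delta$ with $\delta(-1)=-1$ are permuted transitively by the characters of $X_j$. We call $j$ {\bf real}, {\bf complex} or {\bf quaternionic} according as these are orthogonal, not self-dual, or symplectic.

A $\Gamma$-space is {\bf balanced} if, for each $j$, all these $\delta$ occur in $V_j$ with the same multiplicity $d_j$. This is automatic for a realization in which $x\mapsto\omega_x$ is injective, since $\phi(W_F)$ then permutes the isotypic subspaces of $V_j$ transitively. A {\bf parity} is an $X$-invariant element $e\in(\Z/2)^\Lambda$ which vanishes at the real indices. A realization {\bf has parity} $e$ if its sum with some hyperbolic realization is balanced with $d_j\equiv e_j \pmod 2$. It may have several parities, or none.

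Central extensions of $X$ by $\{\pm1\}$ are classified by their squaring maps, which are the quadratic forms $X\to\{\pm1\}$. Let $\Gamma_X$ be the fiber product of all of them over $X$. It is a frame, with $\Lambda$ the set of quadratic forms and with trivial action. If $\#X=2$, it has one real and one complex index. If $\#X=4$, it has eight indices:
\[ \begin{array}{c|cccc}
\Gamma_j&(\Z/2)^3&\Z/4\times\Z/2&D_8&Q_8\\ \hline
\text{number}&1&3&3&1\\
\text{type}&\text{real}&\text{complex}&\text{real}&\text{quaternionic}
\end{array} \]
In these two cases, a balanced space of dimension $2n$ has $n\equiv d_j\pmod2$, where $j$ is the complex index if $\#X=2$ and the quaternionic index if $\#X=4$. Indeed, the other summands have dimension divisible by $4$.

\begin{Lem}\label{L:lift}
Let $\phi$ be tempered and let $X\subset I(\phi)$ have order at most $4$. Then $\phi$, with the inclusion of $X$, is a realization of a frame for which $C\to A_\phi$ is onto. It is also a realization of $\Gamma_X$.
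\end{Lem}

\begin{proof}
Write $\phi$ as an orthogonal sum of pieces $P$, each either irreducible, or equal to $\sigma\oplus\sigma^*$ with $\sigma$ irreducible and not symplectic. Let $Y\subset X$ be the stabilizer of the class of $P$. We claim that $S_P$ contains an extension of $Y$ by $\{\pm1\}$.

This is clear if $P$ is irreducible. If $Y$ fixes $\sigma$, lift a basis of $Y$ to intertwiners of $\sigma$ with square $1$; their commutator is $\pm1$. In the remaining case, the centralizer of the parameter in $\Sp(P)$ is $\C^\times$. A lift of an element which exchanges $\sigma$ and $\sigma^*$ inverts this $\C^\times$, and so has square $\pm1$. An element which fixes $\sigma$ has a lift with square $1$. This proves the claim.

Choose a complement $Z$ of $Y$ in $X$. The pieces can be grouped into orbits $\bigoplus_{z\in Z}P\otimes\omega_z=P\otimes\C[Z]$, on which $Z$ acts by translation. So an extension of $X$ by $\{\pm1\}$ acts on each orbit in the required way. Adjoining the signs on all the pieces gives the first frame. Collecting the orbits according to their quadratic forms gives a realization of $\Gamma_X$.
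\end{proof}

\begin{Lem}\label{L:aux}
Let $\Gamma$ be a frame and $d$ an odd positive integer. Let $d_j\in\{d,2d\}$ be constant on orbits and equal to $2d$ for real $j$. Over some finite extension of $\Q_2(\sqrt{-1})$, there is a balanced realization with multiplicities $d_j$ such that $\mu=1$, the map $x\mapsto\omega_x$ is injective, and the $V_j$ are irreducible and pairwise inequivalent representations of the Weil group.
\end{Lem}

\begin{proof}
Suppose first that $d=1$. Let $V$ be a balanced $\Gamma$-space with the given multiplicities, and put
\[ \mathcal Z=\{(g,\epsilon)\in\Sp(V)\times\hat X: sgs^{-1}=\epsilon(s)g\text{ for all }s\in\Gamma\}. \]
As $V$ is balanced, $\mathcal Z$ maps onto $\hat X$. The kernel $\mathcal Z_0$ is a product of groups $\Sp_2$, $\GL_m$ and $\OO_m$ with $m\leq2$, acting on the multiplicity spaces for $\Gamma$. Let $T$ be a maximal torus of $\mathcal Z$ and $N$ its normalizer. Then $N/T$ is a $2$-group which maps onto $\hat X$. Choose a finite $2$-subgroup $\mathcal G\subset N$ which maps onto $N/T$ and contains the $4$-torsion of $T$.

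The multiplicity spaces are irreducible and inequivalent under $\mathcal G\cap\mathcal Z_0$. So the commutant of this group is the image of $\C[\Gamma]$. Since $(g,\epsilon)$ conjugates $s$ to $\epsilon(s)s$, the commutant of $\mathcal G$ is the image $\C^\Lambda$ of $\C[C]$. Hence the $V_j$ are irreducible and inequivalent under $\mathcal G$. Any finite $2$-group is a Galois group over every dyadic field $F$ of sufficiently large degree, and a surjection $W_F\to\mathcal G$ gives the realization.

For general $d$, let $F_d/F$ be unramified of degree $d$. Since $F$ is dyadic, $F_d^\times$ has a quadratic character of conductor $2$ with $d$ distinct Galois conjugates. It induces an irreducible orthogonal representation $\beta$ of dimension $d$. As $d$ is odd, $\beta$ remains irreducible on the kernel of $W_F\to\mathcal G$. Tensoring the previous realization with $\beta$ proves the lemma.
\end{proof}

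For these realizations, $A_\phi=C/\pm1$. Also, every quadratic character $\omega$ of their base field is a square, because $\omega(-1)=1$. If $\chi^2=\omega\neq1$, the parameter
\begin{equation}\label{E:P}
P_\omega=\chi\oplus\chi^{-1}\qquad\text{has}\qquad w_0=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\in S_{P_\omega},\quad\omega_{w_0}=\omega,\quad w_0^2=-1.
\end{equation}
Its irreducible constituents are not symplectic, so adding it to $\phi$ does not change $A_\phi$. We shall use it to adjust parities.

\section{\bf A Global Identity}\label{S:global}

Call a frame {\bf small} if one of the following holds:
\begin{enumerate}[(1)]
\item $\Lambda$ is a point and $\Gamma=\{\pm1\}\times X$;
\item $\#X=2$;
\item $\#X=4$ and $\Gamma=\Gamma_X$.
\end{enumerate}
In this section we prove Theorem \ref{T:GSpin}(b) and the following proposition.

\begin{Prop}\label{P:key}
Let $(\phi_v)_{v\in\Sigma}$ be a finite family of realizations of a small frame, over arbitrary non-archimedean local fields $F_v$ of characteristic $0$, with a common parity. There is a semisimple representation $\W$ of $\prod_vG_{n_v}(F_v)$ of finite length, and an action $R$ of $X$ on its space, such that $R(x)\W(g)=\prod_v\omega_{x,v}(g_v)\cdot\W(g)R(x)$ and
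\begin{equation}\label{E:key}
\tr\big(\W(\otimes_vf_v)R(x)\big)=\frac1{\#C}\sum_{s\in\Gamma(x)}\ \prod_{v\in\Sigma}T(\phi_v,s)(f_v)\qquad(x\in X).
\end{equation}
\end{Prop}

We begin with two standard applications of the twisted trace formula for general linear groups. In both, $L$ is a totally imaginary number field. A unitary Hecke character of the factor $\GL_1$ is fixed whenever that factor is present.

\begin{Lem}\label{L:glob}
Let $G'$ be a simple datum over $L$. For $w$ in a finite set $\Sigma'$ of finite places, let $\alpha_w\oplus\tau_w\oplus\alpha_w^*$ be a parameter of $G'_w$, with $\tau_w$ discrete and tempered and $\alpha_w$ a sum of characters. (At a split place of a unitary group, the parameter is just $\alpha_w$.) Suppose that at some $u\in\Sigma'$ the parameter is $\tau_u$, and is irreducible on the Weil group. Then there is a $\theta$-stable cuspidal automorphic representation with these parameters at $\Sigma'$, up to unramified twists of the characters in the $\alpha_w$. The twists may be required to lie in any dense Zariski open set.
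\end{Lem}

\begin{proof}
By the twisted trace Paley--Wiener theorem \cite{HL}, there is a function $\tilde f_{\Sigma'}$ whose twisted trace on standard modules is not identically zero, and vanishes except on the permitted twists. We take its factor at $u$ to be a supercusp form. By (M1), its transfer to $G'$ is nonzero. Weak approximation gives $\gamma\in G'(L)$ at which the stable orbital integral of this transfer is nonzero. We may assume that $\gamma$ is strongly regular modulo the center, and is the norm of an element $\tilde\gamma$ which is elliptic and strongly regular at a further place $u'$.

At the other places, choose $\tilde f_w$ whose transfer has nonzero stable orbital integral at $\gamma$, taking the unit outside a large finite set. Take $\tilde f_{u'}$ supported near $\tilde\gamma$. In the non-unitary cases, average over the center so that only the central character belonging to $G'$ is detected. This condition and (M1) at $u$ kill the transfers to all elliptic data other than $G'$.

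The simple trace formula applies to $\tilde f$, with a cuspidal spectral side. By \cite[\S6.4]{KS}, its geometric side is a positive multiple of a sum of stable orbital integrals of $\tilde f^{G'}$. Modulo the center, finitely many stable classes meet the support. After shrinking the support at $u'$, only $\gamma$ and its possible outer conjugate remain, and their contributions are equal and nonzero. So some cuspidal representation has nonzero twisted trace on $\tilde f$. Its local components are generic, hence are standard modules, and the lemma follows.
\end{proof}

\begin{Lem}\label{L:stable}
Let $a\geq1$ and let $u$ be a finite place of $L$. Let $S_{\disc,c}$ be the part of the stable trace formula of $G_a$ with central character $\mu$ and Hecke eigensystem $c$, restricted to functions which are cuspidal at $u$. It vanishes unless $c$ is the eigensystem of an isobaric representation $\Psi\cong\Psi^\vee\otimes\mu$ of $\GL_{2a}$. Suppose that $\Psi$ is a sum of $m$ cuspidal representations, each with this self-duality, and that $\Psi_u$ gives a discrete parameter of $G_a$. Then each $\Psi_w$ gives a parameter of $G_a$, and
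\[ S_{\disc,c}(f)=2^{1-m}\prod_w\Theta_{\Psi_w}(f_w). \]
\end{Lem}

\begin{proof}
By (M1), (M2) and the trace Paley--Wiener theorems, transfer from the twisted $\GL_{2a}\times\GL_1$ to $G_a$ is surjective at each place, as in \cite[\S2.1]{A2}. By the same results, the twisted character of a standard module factors through this transfer only if its parameter comes from $G_a$. Choose $\tilde f$ transferring to $f$, with $\tilde f_u$ cuspidal and transferring to zero for every other datum \cite[I.4.11]{MW}.

The stabilization \cite[X.8]{MW} then has a single term, and gives $S_{\disc,c}(f)=\tilde I_{\disc,c}(\tilde f)$. Here $\tilde I_\disc$ is normalized so that cuspidal representations have coefficient $1$; the constants are those for $\SO_{2a+1}$ in \cite{A2}, and see \cite{GeT} for $a=2$. The first assertion follows.

For the given $\Psi$, the cuspidal summands are distinct. Up to conjugacy, one representation of one Levi subgroup contributes, with one regular twisted Weyl element $w$, and $|\det(w-1)|=2^{m-1}$. By the functional equation of Eisenstein series, the twisted intertwining operator fixes the global Whittaker functional. Hence $\tilde I_{\disc,c}(\tilde f)$ is $2^{1-m}$ times the product of the Whittaker normalized twisted characters of the $\Psi_w$. The factor at $u$ is not identically zero, by (M1). The identity therefore shows that every other factor depends only on the transfer to $G_a$, which finishes the proof.
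\end{proof}

Now fix a small frame and integers $d_j$ as in Lemma \ref{L:aux}, with $d\geq3$. Let $\phi_u$ be the realization given by that lemma, over a field $F_u$. The members of $\Pi_{\phi_u}$ are supercuspidal. Put
\[ z(s)=\sum_{\pi\in\Pi_{\phi_u}}\tr\big(J(s,\pi)\mid\Wh(\pi)\big),\qquad s\in\Gamma. \]

\begin{Lem}\label{L:z}
Let $(\phi_v)_{v\in\Sigma}$ be a finite, possibly empty, family of anisotropic realizations. Suppose that each becomes balanced with multiplicities $d_j$ on adding a hyperbolic realization. Then there exist $\W$ and $R$ as in Proposition \ref{P:key}, but with the term for $s$ in {\upshape(\ref{E:key})} multiplied by $z(s)$.
\end{Lem}

\begin{proof}
\noindent{\bf Step 1: the global field.} After unramified twists, the $\mu_v$ have finite order. Choose a totally imaginary field $\dot F$ with distinct places $v\in\Sigma\cup\{u\}$ having completions $F_v$. Extend the local maps $x\mapsto\omega_{x,v}$ to a homomorphism $x\mapsto\dot\omega_x$ into the quadratic Hecke characters. It is injective, since it is so at $u$. Fix a global Whittaker datum. By (T2), its choice only affects $R$ by a character of $X$.

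Add hyperbolic realizations so that all the $\phi_v$ act on the same balanced $\Gamma$-space $V$. A realization on $V$ is determined by its restrictions to the $V_j$, with $j$ running over representatives for $\Lambda/X$. These are described by $d_j$-dimensional parameters $\tau_j$, as follows. Fix a representation $\delta$ of $\Gamma_j$ as in \S\ref{S:frames}.

\begin{enumerate}[$\bullet$]
\item If $\Gamma_j$ is abelian, let $L_j/\dot F$ be the extension cut out by $X_j$. The $\delta$-eigenspace and its conjugates form a parameter $\tau_j$ of $\GL_{d_j}(L_j\otimes F_v)$, and $V_j$ is induced from it. If $j$ is real, $\tau_j$ is symplectic with similitude $\mu_v$. If $j$ is complex, the character $\delta^2$ of $X_j$ is an involution $\sigma$ of $L_j$. Then $\tau_j$ is a twist of a parameter of the unitary group for $L_j/L_j^\sigma$.

\item If $\Gamma_j$ is $D_8$ or $Q_8$, the characters $\dot\omega_x$ define a projective representation of $W_{\dot F}$ on the space of $\delta$. By Tate's theorem, it lifts to a dihedral representation $\tilde\delta$ with finite image, such that $\delta(s)\tilde\delta(w)\delta(s)^{-1}=\dot\omega_x(w)\tilde\delta(w)$ for $s$ above $x$. Then $V_j=\tilde\delta\otimes\tau_j$. Up to a similitude, $\tau_j$ is symplectic for $D_8$ and orthogonal for $Q_8$.
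\end{enumerate}

Extend the $\mu_v$ to a Hecke character $\dot\mu$ of finite order. If there is a quaternionic index with $d_j$ odd, do so in the following way. Write the local parameters $\tau_j$ as $\chi_v$ times a special orthogonal parameter, extend the $\chi_v$ to $\dot\chi$, and put $\dot\mu=\dot\chi^2\det\tilde\delta$. If instead that $d_j$ is even, extend the discriminant characters of $\tau_j$ to a global character of order at most $2$. In all cases, up to twisting by one Hecke character, the $\tau_j$ at the various places are now local parameters of one global simple datum. The anisotropic part of a realization corresponds to the discrete parts of the $\tau_j$.
\vskip 5pt

\noindent{\bf Step 2: the global parameter.} Replace the hyperbolic parts of the $\tau_j$ by sums of characters and apply Lemma \ref{L:glob}. Quadratic base change and automorphic induction \cite{AC,He} then give automorphic representations $\Phi_j$ over $\dot F$ which correspond to $V_j$. Put $\Phi_{xj}=\Phi_j\otimes\dot\omega_x$ and $\Phi=\boxplus_{j\in\Lambda}\Phi_j$. Each $\Phi_j$ is isomorphic to $\Phi_j^\vee\otimes\dot\mu$. They are cuspidal and distinct, because $\Phi_u$ has parameter $\phi_u$.

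At $v\in\Sigma$, the parameter of $\Phi$ has a $\Gamma$-stable decomposition
\[ \phi_v'=\alpha_v\oplus\phi_v\oplus\alpha_v^*, \]
where $\phi_v$ is the original anisotropic realization. Here $\alpha_v$ is a sum of unramified twists of fixed tempered parameters, each invariant under $X$. We take these twists in general position. Then the representations $\alpha_v\rtimes\pi_0$ are irreducible and pairwise inequivalent, as $\pi_0$ runs over the finitely many constituents of the $T(\phi_v,s)$ and their twists by $X$.
\vskip 5pt

\noindent{\bf Step 3: the trace formula.} Let $G=G_N$ over $\dot F$, where $2N=\dim V$, and let $S$ be a large finite set of places. Let $\mathcal C$ be the space of cusp forms on $G$ with central character $\dot\mu$ which are unramified outside $S$, have the Hecke eigenvalues and infinitesimal character of $\Phi$, and have their components at $u$ in $\Pi_{\phi_u}$. Multiplication by $\dot\omega_x\circ\nu$ defines an action $R$ of $X$ on $\mathcal C$.

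Take $f_u$ to be a sum of matrix coefficients for the members of $\Pi_{\phi_u}$. Proper Levi subgroups then do not contribute, and the stabilization for $(G,\dot\omega_x)$ reads
\begin{equation}\label{E:stab}
\tr\big(\mathcal C(f)R(x)\big)=\sum_H\iota(G,H)\,S^H_{\disc,\Phi}(f^H).
\end{equation}
The elliptic data $H$ are given by pairs $(a,b)$ as in \S\ref{S:descent}. They remain elliptic at $u$, and $f_u^H$ is cuspidal.

Let $r$ be the number of nonzero integers among $a$ and $b$. The group of Galois invariants in $Z(\hat H)$, modulo $Z(\hat G)$, has order $2^{r-1}$, and the groups $\ker^1$ vanish. If $x\neq0$, the datum has outer automorphism group of order $2$, generated by the conjugation taking $s$ to $-s$. Thus $\iota(G,H)=2^{-r}$. If $x=0$, the same weight $2^{-r}$ results on summing over ordered pairs $(a,b)$.

Suppose that $\dot\omega_x=\omega_{E/\dot F}\neq1$, and let $\sigma$ be the involution of $E$. By Lemma \ref{L:stable} and \cite{Mok}, the terms on the right of (\ref{E:stab}) come from pairs $(\Psi_1,\Psi_2)$ of isobaric representations over $E$ with
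\[ \Psi_1^*\cong\Psi_1,\qquad\Psi_2^*\cong\Psi_2^\sigma,\qquad\Phi_E=\Psi_1\boxplus\Psi_1^\sigma\boxplus\Psi_2\boxplus\Psi_2^\sigma. \]
Let $m$ be the number of orbits of $x$ on $\Lambda$. By the uniqueness of isobaric decompositions, $\Psi_1\boxplus\Psi_2$ has one cuspidal summand for each orbit, and each orbit offers two choices.

\begin{enumerate}[$\bullet$]
\item If $xj=j$, the summand is either of the two constituents of $(\Phi_j)_E$. The duality conditions put it in $\Psi_1$ if the elements of $\Gamma(x)$ have square $1$ on $V_j$, and in $\Psi_2$ otherwise.
\item If $xj\neq j$, the summand is $(\Phi_j)_E$, and it may lie in $\Psi_1$ or in $\Psi_2$.
\end{enumerate}

On the other hand, each $s\in\Gamma(x)$ gives such a pair, whose components above $\Sigma\cup\{u\}$ are the eigenspaces of $s$ for $1$ and $i$. Indeed, if $xj=j$, an eigenspace of $s$ in $V_j$ is induced from $\tau_j$ or a conjugate of it, or is $\tau_j|_E$ twisted by a constituent of $\tilde\delta|_E$. If $xj\neq j$, then $s^2=\pm1$ on $V_j\oplus V_{xj}$, and both eigenspaces are $V_j|_E$. These constructions make sense globally. Multiplying $s$ by elements of $C$ shows that all $2^m$ pairs arise, equally often.

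At $u$, each pair is a discrete parameter of $H$. By Lemma \ref{L:stable} and the stable multiplicity formula for unitary groups \cite[Theorem 5.1.2]{Mok}, it contributes $2^{r-m}$ times the product of its local stable characters. Its total weight in (\ref{E:stab}) is therefore $2^{-m}$.

If $x=0$, the pairs are the ordered decompositions $\Phi=\Psi_1\boxplus\Psi_2$. They correspond to the elements of $C$, and the same count applies with $m=\#\Lambda$. In both cases,
\begin{equation}\label{E:average}
\tr\big(\mathcal C(f)R(x)\big)=\frac1{\#C}\sum_{s\in\Gamma(x)}\ \prod_{v\in S}T_{v,s}(f_v).
\end{equation}
Here $T_{v,s}=T(\phi'_v,s)$ for $v\in\Sigma$, and $T_{u,s}=T(\phi_u,s)$. At any other place, $T_{v,s}=T(\Phi_v,s_v)$ for some $s_v$. At a complex place, this is the character of a principal series which does not depend on $s$.
\vskip 5pt

\noindent{\bf Step 4: removing the other places.} The case $x=0$ of (\ref{E:average}) shows that $\mathcal C$ has finite length. By linear independence of twisted characters, the identity holds for each irreducible representation separately. Apply $\Wh$ at every finite place of $S\smallsetminus\Sigma$. At the complex places, take the multiplicity space of the generic constituent of the principal series. These operations commute with $R$. By (T4), they replace $T_{v,s}$ by $1$, except at $u$, where they give $z(s)$.

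This proves the assertion with $\phi'_v$ in place of $\phi_v$. By Step 2, $\pi_0\mapsto\alpha_v\rtimes\pi_0$ is an equivalence between the semisimple categories involved. It commutes with twisting by $X$, through the Whittaker normalized action of $X$ on $\alpha_v$. So (T3) gives the assertion for $\phi_v$.
\end{proof}

We shall use the following elementary fact. Let $z_1,\dots,z_N\in\C$, and let $m_k$ be the mean of their $k$-th powers.
\begin{equation}\label{E:power}
\begin{gathered}
\text{If $m_k=0$ for all $k\geq1$, then all $z_l=0$.}\\
\text{If $m_k=\pm1$ for all $k\geq1$, then all $z_l=m_1$.}
\end{gathered}
\end{equation}
The first statement follows from Newton's identities. For the second, boundedness of the $m_k$ forces $|z_l|\leq1$, and then $|m_1|=1$ forces equality.

\begin{proof}[{\bf Proof of Proposition \ref{P:key} and Theorem \ref{T:GSpin}(b)}]
By (T3), it suffices to prove the proposition for anisotropic realizations. If they have a common parity, Lemma \ref{L:z} applies for $d$ large. It is then enough to show that $z$ is a character of $X$, for we may twist $R$ by it.

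Apply Lemma \ref{L:z} to $k-1$ copies of $\phi_u$. In each factor, project onto $\Pi_{\phi_u}$ and apply $\Wh$. We find that, for every $k\geq1$,
\[ x\longmapsto\frac1{\#C}\sum_{s\in\Gamma(x)}z(s)^k \]
is the character of a representation of $X$. If $z=1$ on $C$, these representations are one-dimensional, and (\ref{E:power}) shows that $z$ is a character of $X$. By (T4), we have $z(\pm1)=1$. So the proposition holds for frames of type (1).

Next let $\phi$ be any tempered parameter. By Lemma \ref{L:lift}, some group $X$ of commuting involutions in the centralizer of $\phi$ maps onto $A_\phi$. Thus $\phi$ is a realization of $\{\pm1\}\times X$, with all $\omega_x$ trivial. It has parity $0$, because the eigenspaces of $X$ have even dimension. The proposition, for this single realization, gives
\[ T(\phi,a)=\sum_{\pi\in\Pi_\phi}\tr(a\mid M_\pi)\cdot\tr\pi\qquad(a\in A_\phi), \]
for certain nonzero representations $M_\pi$ of $A_\phi$. In particular, $T(\phi,a)$ is supported on $\Pi_\phi$. By (T4), it follows that $z=1$ on $C$ for every small frame. This proves the proposition.

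Suppose that $\phi$ is discrete with $m$ constituents, so that $\#A_\phi=2^{m-1}$. We use the stabilization of the elliptic inner product \cite{A1}, \cite[I.4.17]{MW}, as in \cite[\S6.5]{A2}. Applied to the twisted $\GL_{2n}\times\GL_1$, it gives $\|\Theta_\phi\|^2=2^{m-1}$. Applied to $G_n$, it shows that the $T(\phi,a)$ are mutually orthogonal, and that $\|T(\phi,a)\|^2=2\|\Theta^H_\phi\|^2=2^{m-1}$ for $a\neq1$. Discrete series characters are orthonormal. So, if $N_{\eta,\pi}$ is the multiplicity of $\eta$ in $M_\pi$, the rows of the matrix $N$ are orthonormal. Its entries are non-negative integers and no column is zero. Hence it is a permutation matrix, and (b) holds for $\phi$.

For tempered $\phi$, (M3) now gives $\dim M_\pi=1$ and $\#\Pi_\phi=\#A_\phi$. By \cite{A1}, every tempered character is a combination of characters induced from transfers of stable elliptic ones. By (M2) and (T3), it is thus a combination of distributions $T(\phi',a)$, with $\phi'$ tempered and $a\in A_{\phi'}$. Two distinct members of $\Pi_\phi$ with the same $\eta$ would have equal coefficients in all of these, which is impossible. This proves (b).
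\end{proof}

\section{\bf Multiplication of the Operators $J(s,\pi)$}\label{S:signs}

\begin{Lem}\label{L:unit}
Theorem \ref{T:GSpin}{\upshape(a)} holds. Moreover, if $\pi\in\Pi_\phi$ and $s\in A_\pi$, then $J(s,\pi)^2=\pm1$.
\end{Lem}

\begin{proof}
The case $\omega_s=1$ was treated above. Otherwise, take the first frame of Lemma \ref{L:lift} for the group generated by $x=\omega_s$. Let $\pi$ be any irreducible representation fixed by $\omega_s$, and $B$ an intertwiner with $B^2=1$. Write $J(t,\pi)=z_tB$ for $t\in\Gamma(x)$.

Apply Proposition \ref{P:key} to $2k$ copies of $\phi$. The multiplicity of $\pi^{\boxtimes2k}$ in $\W$ is $1$ if $\pi\in\Pi_\phi$, and $0$ otherwise. Since $R(x)^2=1$, the mean of the $z_t^{2k}$ is $\pm1$ in the first case and $0$ in the second. Now apply (\ref{E:power}) to the numbers $z_t^2$.
\end{proof}

For $\pi\in\Pi_\phi$ and $s,t\in A_\pi$, we may therefore define a scalar by
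\[ J(s,\pi)J(t,\pi)=\kappa_\pi(s,t)J(st,\pi). \]
When $\phi$ is a realization of $\Gamma$ and $\pi$ is fixed by all the $\omega_x$, we pull back $\kappa_\pi$ to $\Gamma\times\Gamma$ and $\eta_\pi$ to $C$.

\begin{Prop}\label{P:universal}
Fix a small frame and a parity $e$. For each $X$-invariant character $\eta$ of $C/\pm1$, there is a function $\kappa_{e,\eta}:\Gamma\times\Gamma\to\{\pm1\}$ with the following property. If $\phi$ is a realization of parity $e$, over any field, and $\pi\in\Pi_\phi$ is fixed by $X$ with $\eta_\pi|_C=\eta$, then $\kappa_\pi=\kappa_{e,\eta}$ on $\Gamma\times\Gamma$. Moreover,
\[ \kappa_{e,\eta\eta'}=\kappa_{e,\eta}\,\kappa_{e,\eta'}. \]
If $\eta\neq1$, then $\sum_{s\in\Gamma(x)}J(s,\pi)=0$ for all $x$.
\end{Prop}

\begin{proof}
Consider a family of such pairs $(\phi_v,\pi_v)$. The multiplicity of $\boxtimes_v\pi_v$ in $\W$ is $1$ if $\prod_v\eta_{\pi_v}$ is trivial on $C$, and $0$ otherwise. The second case gives the last assertion. In the first case, the mean of the operators $\bigotimes_vJ(s,\pi_v)$ over $\Gamma(x)$ is the involution $R(x)$. By Lemma \ref{L:unit}, each of them is $R(x)$ times a root of unity. So each equals $R(x)$, and therefore $\prod_v\kappa_{\pi_v}=1$.

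Every $\eta$ occurs for the realization of Lemma \ref{L:aux}, by Theorem \ref{T:GSpin}(b) and (\ref{E:equiv}). Families with two members now show that $\kappa_{e,\eta}$ is well defined and has square $1$. Families with three members show that it is multiplicative in $\eta$.
\end{proof}

For indices $j$ and $j'$, let $\eta_{j,j'}$ denote the character $c\mapsto c_jc_{j'}$ of $C$.

\begin{Prop}\label{P:a}
For $a\in A_\phi$ and $t\in A_\pi$, one has $J(at,\pi)=\eta_\pi(a)J(t,\pi)$.
\end{Prop}

\begin{proof}
We may assume that $\omega_t\neq1$. Take the first frame of Lemma \ref{L:lift} for the group generated by $\omega_t$. Multiply it by $\{\pm1\}$, which adds a fixed real index $o$ with $V_o=0$. We must show that $\kappa_{e,\eta}=1$ on $C\times\Gamma$. The complex indices are fixed by $X$, and there are no quaternionic ones. By multiplicativity, it suffices to treat two kinds of $\eta$, and we may use any realization of parity $e$.
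\vskip 5pt

\noindent{\bf Case 1:} $\eta$ is trivial on the factors of $C$ with complex index. Take $\omega_x=1$ and $\mu=1$. For each orbit of real indices, choose an irreducible representation $\Delta$ of $\Gamma$ belonging to it. It is orthogonal, of dimension the size of the orbit. Let $\phi=\bigoplus\Delta\otimes\tau_\Delta$, where the $\tau_\Delta$ are distinct irreducible symplectic parameters.

This realization has every parity, since $\delta\oplus\delta^{-1}$ with the trivial parameter is hyperbolic for a complex index. The centralizer of $\phi$ is $\prod\OO(\Delta)$, so $\eta$ is the pullback of a product of determinants, which is a character of $A_\phi$. Hence $\kappa_{e,\eta}=1$ by Theorem \ref{T:GSpin}(b).
\vskip 5pt

\noindent{\bf Case 2:} $\eta=\eta_{j,o}$ with $j$ complex. Apply Lemma \ref{L:aux} to the quotient frame with indices $j$ and $o$, taking $d_j\equiv e_j$. For each other complex index at which $e$ is odd, add a copy of (\ref{E:P}). We obtain a realization of parity $e$ for which $A_\phi$ has order $2$, with nontrivial character $\eta$. So $J(at,\pi)$ depends only on $t$ and $\eta(a)$. Its sum over $a\in C$ vanishes by Proposition \ref{P:universal}, which gives the claim.
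\end{proof}

Thus $\kappa_\pi$ descends to a normalized $2$-cocycle $\kappa_\pi(x,y)$ on $I(\pi)$, which we write additively. If $s$ and $t$ lift $x$ and $y$, put
\[ q(x)=\eta_\pi(s^2),\qquad b(x,y)=\eta_\pi(sts^{-1}t^{-1})=q(x+y)q(x)q(y). \]
By (\ref{E:equiv}) and Proposition \ref{P:a},
\begin{equation}\label{E:comm}
J(t,\pi)J(s,\pi)J(t,\pi)^{-1}=b(x,y)J(s,\pi),\qquad J(ts,\pi)=b(x,y)J(st,\pi).
\end{equation}
Consequently $\kappa_\pi$ is symmetric. Its values are $\pm1$, by Lemma \ref{L:lift} and Proposition \ref{P:universal}. It therefore defines an abelian extension of $I(\pi)$ by $\{\pm1\}$.

\begin{Prop}\label{P:square}
One has $\kappa_\pi(x,x)=1$ for all $x\in I(\pi)$.
\end{Prop}

\begin{proof}
Apply Proposition \ref{P:universal} to $\Gamma_X$ with $X=\{0,x\}$. The parity is determined by $n$ modulo $2$, and $\eta_\pi|_C$ is determined by $q(x)$. So, for each parity of $n$, either $\kappa_\pi(x,x)=1$ always, or $\kappa_\pi(x,x)=q(x)$ always.

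The function $x\mapsto\kappa_\pi(x,x)$ is a homomorphism, being the squaring map of an abelian extension. It thus suffices to find, for each parity of $n$, an example in which $q$ is not a homomorphism. Apply Lemma \ref{L:aux} to $\Gamma_X$ with $\#X=4$, and take $\eta_\pi=\eta_{j,o}$, where $j$ is quaternionic and $o$ is the trivial form. Then $q=-1$ on all three nonzero elements of $X$.
\end{proof}

The extension defined by $\kappa_\pi$ is thus elementary abelian, and so it splits. In other words, there is a function $\varepsilon:I(\pi)\to\{\pm1\}$ with $\varepsilon(0)=1$ and
\begin{equation}\label{E:eps}
\kappa_\pi(x,y)=\varepsilon(x)\varepsilon(y)\varepsilon(x+y).
\end{equation}
This is $1$ if $x$ and $y$ are linearly dependent. Otherwise it depends only on the plane $X$ which they span, and we denote it by $\kappa_\pi(X)$.

\begin{Prop}\label{P:two}
There are signs $k_D$ and $k_Q$, depending only on $n$ modulo $2$, with the following property. Let $X\subset I(\pi)$ be a plane, regard $\phi$ as a realization of $\Gamma_X$, and write $\eta_\pi(c)=\prod_{j\in\Lambda'}c_j$ for $c\in C$. If $\Lambda'$ contains $m_D$ indices of type $D_8$ and $m_Q$ of type $Q_8$, then
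\[ \kappa_\pi(X)=k_D^{m_D}k_Q^{m_Q}. \]
\end{Prop}

\begin{proof}
Let $o$ be the trivial form. By Proposition \ref{P:universal}, we have $\kappa_\pi(X)=\prod_{j\in\Lambda'}k_e(j)$, where $k_e(j)$ is the value of $\kappa_{e,\eta_{j,o}}$ on lifts of a basis of $X$. Clearly $k_e(o)=1$.

Let $j$ be a complex index. Choose a basis $x,y$ of $X$, with lifts $s,t$, such that $s^2=-1$ and $t^2=1$ in $\Gamma_j$. We make two observations.
\vskip 5pt

\noindent{\em First, $k_e(j)=1$ for every $e$.} Apply Lemma \ref{L:aux} to the frame over $\{0,x\}$ with one fixed real index and two complex ones, taking the multiplicities of the latter equal and congruent to $e_j$. Call the summands $V_o$, $V'$ and $V''$. Let $t$ act on them by $1$, $1$ and $-1$, and put $\omega_y=1$. This is a realization of $\Gamma_X$ with $V_j=V'\oplus V''$. If $e$ is odd at the quaternionic index, add $P_{\omega_x}$, with $s=w_0$ and $t=\diag(i,-i)$.

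The result has parity $e$. Indeed, $V_o$ can be balanced by a hyperbolic summand. For the other two complex indices, $\delta$ and $\delta^{-1}$ lie in different orbits of the Weil group, so that hyperbolic summands of every multiplicity exist. The character of $A_\phi$ which is $-1$ exactly on the signs of $V_o$ and $V'$ pulls back to $\eta_{j,o}$. Since $\omega_y=1$, the cocycle of the corresponding representation is trivial on $\Gamma_X$.
\vskip 5pt

\noindent{\em Second, $k_e$ does not depend on $e_j$.} Start from a realization of $\Gamma_X$ given by Lemma \ref{L:aux}, and add $P_{\omega_x}\otimes(1\oplus\omega_y)$. This does not change $A_\phi$. On the new summand, let $t$ exchange the two lines of the second factor, and let $s$ act by
\[ w_0\otimes1\qquad\text{or}\qquad w_0\otimes\diag(1,-1). \]
With the first choice, the summand has index $j$ and multiplicity $1$. With the second, it has an index of type $D_8$ and multiplicity $2$. So the parities of the two realizations differ exactly at $j$. The two maps $\Gamma_X\to A_\varphi$ coincide, because the signs on the two halves of the new summand lie in $S_\phi^0$. This proves the claim.
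\vskip 5pt

Hence $k_e$ depends only on the quaternionic coordinate of $e$, which for our given $\phi$ is $n$ modulo $2$. Finally, $\kappa_\pi(X)$ does not depend on a choice of basis, and the automorphisms of $X$ permute the three indices of type $D_8$ transitively. So $k_e$ takes the same value on all three.
\end{proof}

In the notation of the proposition, $b(x,y)=(-1)^{m_D+m_Q}$ for a basis $x,y$ of $X$. Suppose we know that $k_D=k_Q$. If both are $1$, then $J(\cdot,\pi)$ is a homomorphism. If both are $-1$, then $\kappa_\pi=b$, and (\ref{E:comm}) shows that $J(\cdot,\pi)$ is an anti-homomorphism. So Theorem \ref{T:GSpin}(c) is reduced to the equality $k_D=k_Q$.

\begin{Prop}
If $n$ is even, then $k_D=k_Q$.
\end{Prop}

\begin{proof}
Apply Lemma \ref{L:aux} to $\Gamma_Y$ with $Y=(\Z/2)^3$. Every $V_j$ has dimension divisible by $4$, so $n$ is even. Let $\pi$ correspond to $\eta_{j,o}$, where $j$ is the form $(-1)^{x_1x_2+x_3}$. Then $Y\subset I(\pi)$.

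There are four planes $X\subset Y$ which do not contain $(0,0,1)$. The form $j$ has type $Q_8$ on the plane $x_3=x_1+x_2$, and type $D_8$ on the other three. So the product of the four signs $\kappa_\pi(X)$ is $k_D^3k_Q$. On the other hand, each nonzero vector of $Y$ lies on an even number of these planes. By (\ref{E:eps}), the product is $1$.
\end{proof}

This argument is not available for odd $n$, since $I(\phi)$ then has order at most $4$.

\section{\bf An $L$-packet of $\SO_7$}\label{S:example}

\begin{Prop}\label{P:odd}
If $n$ is odd, then $k_D=k_Q$.
\end{Prop}

By Proposition \ref{P:two}, one example suffices. Let $p\equiv3\pmod4$ be large, let $F=\Q_p(\sqrt p)$, and let $\gamma$ be the nontrivial automorphism of $F$. Use the Whittaker datum given by the standard pinning and $\psi=\psi_0\circ\mathrm{Tr}_{F/\Q_p}$, where $\psi_0$ is trivial on $p\Z_p$ but not on $\Z_p$. It is $\gamma$-invariant, and $\psi$ is trivial on the maximal ideal of $\mathcal O_F$ but not on $\mathcal O_F$.

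In the tame quotient of $W_{\Q_p}$, let $\tau_0$ generate the inertia group, and let $\mathrm{Fr}\in W_F$ satisfy $\mathrm{Fr}\,\tau_0\,\mathrm{Fr}^{-1}=\tau_0^p$. Then $\tau=\tau_0^2$ generates the tame inertia group of $F$. Define two representations of $W_F$ by
\[ \sigma(\tau)=\sigma'(\tau)=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad\sigma(\mathrm{Fr})=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\sigma'(\mathrm{Fr})=\begin{pmatrix}0&1\\1&0\end{pmatrix}. \]
The first is symplectic with image $Q_8$, and the second is orthogonal with image $D_8$. If $S_2$ is the standard representation of $\SL_2(\C)$, then
\[ \phi=\sigma\oplus(\sigma'\boxtimes S_2) \]
is a discrete parameter of $G_3$ with $\mu=1$. The group $A_\phi$ has order $2$ and is generated by $a=(-1,1)$. Let $\pi\in\Pi_\phi$ have $\eta_\pi(a)=-1$. It is a representation of $\SO_7(F)$, and $\eta_\pi$ is Arthur's character, being given by the same identities. By M\oe glin's criterion \cite[Theorem 3.3]{X3}, $\pi$ is supercuspidal.

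The elements $r=\phi(\tau)$ and $s=\phi(\mathrm{Fr})$ lie in $S_\phi$. The character $\omega_r$ is unramified and nontrivial, and $\omega_s$ is tamely ramified. Since $r$ and $s$ generate $Q_8$ on the first summand and $D_8$ on the second, Proposition \ref{P:two} gives
\begin{equation}\label{E:last}
J(r,\pi)J(s,\pi)=k_Dk_Q\,J(rs,\pi).
\end{equation}
We evaluate both sides on the vectors fixed by $K^+$, the first congruence subgroup of $K=G_3(\mathcal O_F)$.

\begin{Lem}\label{L:positive}
The trace of $J(r,\pi)$ on $\pi^{K^+}$ is positive.
\end{Lem}

\begin{proof}
We use the fundamental lemma for principal congruence subgroups \cite{F}, in the following form. Let $H$ be an unramified endoscopic group of an unramified group $G$, with $p$ large. Normalize transfer by an integral pinning and $\psi$. Then the idempotent of $K_G^+$ transfers to
\[ c(G,H)=p^{-(\dim G-\dim H)/2}\,\frac{\#G(\mathbb F_p)}{\#H(\mathbb F_p)} \]
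times the idempotent of $K_H^+$. To see the sign, start from the fundamental lemma for Lie algebras, which is normalized by an unramified additive character, and multiply the variables by a uniformizer. This changes the discriminant factor by a positive number. It changes the rest of the transfer factor by scaling the pinning, which amounts to replacing the unramified character by $\psi$. By (T5), the statement also applies to $(G_3,\omega_r)$.

Both $r$ and $ar$ have eigenvalues $\pm i$. So $T(\phi,r)$ and $T(\phi,ar)$ are transfers of stable characters $\Theta$ and $\Theta'$ of the unramified group $\UU_3$. By Proposition \ref{P:a},
\[ T(\phi,r)(f)-T(\phi,ar)(f)=2\tr\big(\pi(f)J(r,\pi)\big). \]
It thus suffices to show that $D(\Theta)>D(\Theta')$, where $D$ denotes the dimension of the space fixed by the first congruence subgroup of a hyperspecial subgroup of $\UU_3$.

The parameters of $\Theta$ and $\Theta'$ have the form $\lambda_1\oplus(\lambda_2\boxtimes S_2)$, with tame characters $\lambda_1$ and $\lambda_2$. On the $i$-eigenspace of $r$, the element $\tau$ acts by a scalar, so $\lambda_1/\lambda_2$ is unramified for $\Theta$. For $\Theta'$, it takes the value $-1$ on $\tau$.

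In either case, by \cite[\S\S12--13]{R} and \cite{Mok}, the packet is $\{\pi^2,\pi^s\}$. Here $\pi^2$ is the generic constituent of a principal series of length two, and $\pi^2-\pi^s$ is the transfer of a tame twist of the Steinberg representation of $\UU_2\times\UU_1$. Since $c(\UU_3,\UU_2\times\UU_1)=p^2-p+1$, we get
\begin{equation}\label{E:diff}
D(\pi^2)-D(\pi^s)=p(p^2-p+1).
\end{equation}
The fixed vectors in the principal series form a principal series of $\UU_3(\mathbb F_p)$ with two irreducible summands. Their dimensions are $1$ and $p^3$ if $\lambda_1/\lambda_2$ is unramified, and $p^2-p+1$ and $p(p^2-p+1)$ otherwise. Both constituents of the $p$-adic principal series have nonzero fixed vectors, so $\pi^2$ accounts for exactly one summand. By (\ref{E:diff}), it is the larger one. Therefore
\[ D(\Theta)=2p^3-p(p^2-p+1),\qquad D(\Theta')=p(p^2-p+1), \]
and the difference is $2(p^2-p)>0$.
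\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{P:odd}}]
By the lemma, $\pi^{K^+}\neq0$. Since $\pi$ is supercuspidal, $\pi^{K^+}$ is an irreducible representation of $K/K^+$ \cite{MP}. The operator $J(r,\pi)$ commutes with $K$, because $\omega_r$ is unramified. It therefore acts on $\pi^{K^+}$ by a scalar, which is $1$ by Lemmas \ref{L:unit} and \ref{L:positive}.

Put $\phi^\gamma(w)=\phi(\tau_0w\tau_0^{-1})$. We have $\tau_0\,\mathrm{Fr}\,\tau_0^{-1}=\tau^l\,\mathrm{Fr}$, where $l=(1-p)/2$ is odd. Choose $\zeta$ with $\zeta^2=i^l$, and let $h\in\Sp(V)$ act by $\diag(\zeta,\zeta^{-1})$ on both $\sigma$ and $\sigma'$. Then $h^2=r^l$, the element $h$ commutes with $r$ and $a$, and $shs^{-1}=h^{-1}$. As $r^2=-1$, it follows that
\[ \phi^\gamma=h\phi h^{-1},\qquad h^{-1}sh=r^{-l}s=\pm rs. \]
By transport of structure and (T2), the automorphism $\gamma$ of $G_3(F)$ fixes $T(\phi,1)$ and $T(\phi,a)$, and carries $T(\phi,s)$ to $T(\phi^\gamma,s)=T(\phi,rs)$. Hence there is an operator $B_\gamma$ on $\pi$ with
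\[ B_\gamma\pi(g)B_\gamma^{-1}=\pi(\gamma g),\qquad B_\gamma J(s,\pi)B_\gamma^{-1}=J(rs,\pi). \]
Since $F/\Q_p$ is totally ramified, $\gamma$ acts trivially on $K/K^+$. So $B_\gamma$ is a scalar on $\pi^{K^+}$. This space is stable under $J(s,\pi)$, because $\omega_s$ is tame. We conclude that $J(rs,\pi)=J(s,\pi)=J(r,\pi)J(s,\pi)$ on $\pi^{K^+}$, and (\ref{E:last}) gives $k_Dk_Q=1$.
\end{proof}

This completes the proof of Theorem \ref{T:GSpin}, and with it that of the Main Theorem.

\end{document}
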